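\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage,hyperref}

\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}

\newcommand{\nc}{\newcommand}
\nc{\ssec}{\subsection}
\nc{\sssec}{\subsubsection}
\nc{\fg}{\mathfrak{g}} \nc{\fh}{\mathfrak{h}} \nc{\fb}{\mathfrak{b}}
\nc{\fn}{\mathfrak{n}} \nc{\fk}{\mathfrak{k}} \nc{\fl}{\mathfrak{l}}
\nc{\fc}{\mathfrak{c}} \nc{\ft}{\mathfrak{t}} \nc{\fz}{\mathfrak{z}}
\nc{\fI}{\mathfrak{i}} \nc{\Sl}{\mathfrak{sl}}
\nc{\hfg}{\widehat{\fg}} \nc{\cfg}{\check{\fg}} \nc{\hG}{\check{G}}
\nc{\bC}{\mathbb{C}} \nc{\bZ}{\mathbb{Z}} \nc{\bF}{\mathbb{F}}
\nc{\bU}{\mathbb{U}} \nc{\bV}{\mathbb{V}} \nc{\bM}{\mathbb{M}}
\nc{\bH}{\mathbb{H}} \nc{\kk}{\Bbbk}
\nc{\cZ}{\mathcal{Z}} \nc{\cO}{\mathcal{O}} \nc{\cA}{\mathcal{A}}
\nc{\cH}{\mathcal{H}} \nc{\cC}{\mathcal{C}} \nc{\cS}{\mathcal{S}}
\nc{\bO}{\overline{\cO}} \nc{\bA}{\overline{\cA}}
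\nc{\Op}{\mathrm{Op}} \nc{\Res}{\mathrm{Res}} \nc{\Ind}{\mathrm{Ind}}
\nc{\irr}{\mathrm{irr}} \nc{\ev}{\mathrm{ev}} \nc{\ad}{\mathrm{ad}}
\nc{\Ad}{\mathrm{Ad}} \nc{\gr}{\mathrm{gr}} \nc{\Sym}{\mathrm{Sym}}
\nc{\Spec}{\mathrm{Spec}\,} \nc{\MT}{\mathrm{MT}}
\nc{\pp}[1]{(\!(#1)\!)} \nc{\bb}[1]{[\![#1]\!]}

\begin{document}
\title{Central supports of critical level modules and the irregular type of opers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\fg$ be a simple complex Lie algebra, let $\fk$ be an open subalgebra of the pro-nilpotent radical of an Iwahori subalgebra of $\fg\pp{t}$, and let $\psi$ be a character of $\fk$. We determine the central support of the critical level module induced from $\psi$. It is the closure of the set of opers whose irregular type is the polar part of the spectrum of an element of $\psi+\fk^\perp$. The proof replaces the higher residue of an oper by a residue, defined in positive characteristic, which retains the whole irregular type. We also show that, for every $\fg$ and every $\mu\in\fg^*$, the conjecture of Feigin, Frenkel and Toledano Laredo on shift of argument subalgebras holds up to seminormalization.
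\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In the local geometric Langlands program of Frenkel and Gaitsgory \cite{FG}, the parameter of a critical level representation of an affine Kac-Moody algebra is its central character. By a theorem of Feigin and Frenkel \cite{FF}, this is an oper for the dual group. A basic problem is to read off the wild ramification of the oper from the action of small subalgebras on the representation. For $p$-adic groups, this is the problem of matching types with parameters restricted to wild inertia. In the Kac-Moody setting it takes a concrete form: \emph{given a character of an open pro-nilpotent subalgebra, on which opers is the induced module supported?} The answer is known for several special families of characters. In this paper we give it in general.

Our starting point is Kamgarpour's compatibility theorem \cite{Kam}. He attaches to an irregular oper a \emph{higher residue}, and identifies it with a central character of a jet algebra by comparing both with the Miura transformation. The higher residue records only the most singular coefficients of an oper, and these do not in general determine the irregular type. We carry out the same comparison after reduction modulo $p$. There the jet algebras have a much larger centre, and the corresponding residue sees the entire irregular type.

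\ssec{Recollections on the centre at the critical level}

\sssec{Notation}
Let $\fg=\fn^-\oplus\fh\oplus\fn$ be a simple complex Lie algebra of rank $\ell$, with adjoint group $G$, Weyl group $W$ and degrees $d_1,\dots,d_\ell$. Let $\cfg$ be the Langlands dual Lie algebra, with Cartan subalgebra $\fh^*$ and adjoint group $\hG$. We write $x_j=xt^j$. The affine algebra $\hfg$ at the critical level has the bracket
\[
[x_i,y_j]=[x,y]_{i+j}+i\delta_{i,-j}\kappa(x,y)\mathbf 1,
\]
where $\kappa$ is $-\frac12$ times the Killing form. All modules are smooth and $\mathbf 1$ acts as the identity. We identify $\fg^*\pp t$ with the continuous dual of $\fg\pp t$ by the pairing $\Res\,\langle\varphi,y\rangle dt$.

\sssec{Opers}
Fix a Kostant slice $\check f+\bigoplus_i\bC\check e_i\subset\cfg$, defined over $\mathbb Q$, with $\check e_i$ of principal degree $d_i-1$. Every oper $\chi$ on the punctured disk has a unique representative
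\begin{equation}\label{eq:oper}
\nabla=\partial_t+\check f+\sum_i v_i(t)\check e_i,\qquad v_i(t)=\sum_j v_{i,j}t^j\in\bC\pp t.
\end{equation}
Define invariant polynomials on $\cfg$ by $P_i(-\check f-\sum_j v_j\check e_j)=v_i$. By Chevalley's restriction theorem, we also regard $P=(P_1,\dots,P_\ell)$ as a map from $\fh^*$, or from $\fg^*$, to $\fc:=\fh^*/W=\mathbb A^\ell$.

\sssec{The centre and the higher residue}
For $n\geq1$, let $\Op_n$ be the scheme of opers with $v_i\in t^{-nd_i}\bC\bb t$, and let $\cZ_n=\bC[v_{i,j}]_{j\geq-nd_i}$ be its ring of functions. Let $\fg_n=\fg[t]/t^n$, and let $\bU_n$ be the $\hfg$-module induced from the trivial character of $t^n\fg\bb t$. The Feigin-Frenkel Isomorphism identifies the centre of the category of $\hfg$-modules with the algebra of functions on opers. By \cite[Theorem 3.7.9]{BD}, the centre acts on $\bU_n$ through $\cZ_n$. The main result of \cite{Kam} matches the subalgebra generated by the first $n$ coefficients of each $v_i$ with the centre of $U(\fg_n)$.

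\ssec{Support theorem}

\sssec{Irregular types}
By the Levelt-Turrittin theorem in the form given in \cite{BV}, there is a root $s=t^{1/r}$ such that \eqref{eq:oper} is $\hG\pp s$-gauge equivalent to
\begin{equation}\label{eq:LT}
\partial_t-\lambda+t^{-1}A,\qquad \lambda\in t^{-1}s^{-1}\fh^*[s^{-1}],\quad A\in\cfg,\quad [A,\lambda]=0.
\end{equation}
The $W$-orbit of $\lambda$ depends only on the underlying connection. It is the \emph{irregular type} $\irr(\chi)$.

Let $\overline F$ be an algebraic closure of $\bC\pp t$, with valuation ring $\bO$. An \emph{eigenvalue} of $a\in\fc\pp t$ is an element $y\in\fh^*\otimes\overline F$ with $P(y)=a$. We let $\irr(a)$ denote the $W$-orbit of $y$ in $\fh^*\otimes(\overline F/t^{-1}\bO)$. For $\varphi\in\fg^*\pp t$, we put $\irr(\varphi)=\irr(P(\varphi))$. The last two definitions make sense over any algebraically closed ground field.

\sssec{}
Let $\fI^+=\fn+t\fg\bb t$. Let $\fk\subseteq\fI^+$ be an open subalgebra and let $\psi$ be a continuous character of $\fk$. Choose $n$ so that $t^n\fg\bb t\subseteq\ker\psi$. Let $\bM(\psi)$ be the $\hfg$-module induced from $\psi$; it is a quotient of $\bU_n$. Let $\psi+\fk^\perp\subset\fg^*\pp t$ denote the set of functionals extending $\psi$, and put
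\[
\Sigma(\psi)=\{\text{opers }\chi \mid \irr(\chi)=\irr(\varphi)\text{ for some }\varphi\in\psi+\fk^\perp\}.
\]

\begin{thm}\label{t:main}
The scheme-theoretic support of $\bM(\psi)$ is integral and equals the closure of $\Sigma(\psi)$. In particular, $\Sigma(\psi)\subseteq\Op_n$, and an element of $\cZ_n$ annihilates $\bM(\psi)$ if and only if it vanishes on $\Sigma(\psi)$.
\end{thm}

Thus, if a module with central character $\chi$ contains a nonzero $\psi$-eigenvector for $\fk$, then $\chi$ lies in the closure of $\Sigma(\psi)$.

\sssec{Earlier cases}
Congruence and Iwahori subalgebras are treated in \cite{BD} and \cite{FG}. The leading coefficients of the opers in the support are computed in \cite[Theorem 5.6]{FFTL} and \cite{Kam}. Chen and Kamgarpour \cite{CK} bound the slope when $\fk$ is a Moy-Prasad subalgebra and $\psi=0$. Central supports are determined for affine generic characters by Zhu \cite{Zhu}, for epipelagic characters by Chen and Yi \cite{CY}, and for toral supercuspidal data by Yi \cite{Yi}. In these three works the leading term of $\psi$ is regular semisimple.

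Theorem \ref{t:main} makes no genericity assumption. It allows nilpotent leading terms and connections with several slopes. For example, take $\fk=t\fg\bb t$ and let $\psi$ be given by an arbitrary $\mu\in\fg^*=(t\fg\bb t/t^2\fg\bb t)^*$. The support is then described by the spectra of the elements of $t^{-2}(\mu+t\fg^*\bb t)$. For nilpotent $\mu$, the leading coefficient of the oper does not distinguish $\mu$ from $0$.

\ssec{Shift of argument subalgebras}

\sssec{}
Let $\fg_-=t^{-1}\fg[t^{-1}]$, and let $\fz\subset U(\fg_-)$ be the algebra of $\fg[t]$-invariants in the vacuum module. For $\mu\in\fg^*$, consider the homomorphism
\begin{equation}\label{eq:shift}
U(\fg_-)\to U(\fg)[u^{-1}],\qquad x_{-k}\mapsto xu^{-k}+\delta_{k,1}\mu(x).
\end{equation}
The coefficients of the image of $\fz$ generate a commutative subalgebra $\cA_\mu\subset U(\fg)$; see \cite{Ryb} and \cite{FFTL}. Its associated graded contains the Mishchenko-Fomenko algebra $\bA_\mu\subset\Sym(\fg)$, generated by the derivatives $\partial_\mu^kP_i$.

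Feigin, Frenkel and Toledano Laredo \cite{FFTL} conjectured that $\gr\,\cA_\mu=\bA_\mu$ for every $\mu$, and proved this for regular $\mu$. Futorny and Molev \cite{FM} proved it in type A, and Molev and Yakimova \cite{MY} proved it in type C. Our method gives the following result in all types.

\begin{thm}\label{t:shift}
For every $\fg$ and every $\mu\in\fg^*$, the morphism $\Spec\gr\,\cA_\mu\to\Spec\bA_\mu$ is finite, birational and bijective. In particular, $\gr\,\cA_\mu$ is finitely generated, and it equals $\bA_\mu$ whenever $\bA_\mu$ is seminormal.
\end{thm}

The last assertion applies, for instance, whenever $\bA_\mu$ is a polynomial algebra. We do not prove the conjecture when $\bA_\mu$ fails to be seminormal.

\ssec{The method}
To an oper $\chi$ in characteristic $p$ we attach a point $\Res_p(\chi)\in\fc\pp t$, the $p$-th root of the invariants of its $p$-curvature. In \S\ref{s:residue} we prove that $\Res_p$ is compatible with the $p$-centres of the jet algebras. As in \cite{Kam}, this is checked through the Miura transformation. In \S\ref{s:types} we show that $\Res_p(\chi)$ has the irregular type of $\chi$, and that the rest of the spectrum moves freely within $\psi+\fk^\perp$. The two theorems are deduced in \S\ref{s:proofs}.

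Several ingredients come from elsewhere. Proposition \ref{p:identity} is an affine form of the relations in Veldkamp's theorem \cite{Vel}. Modular versions of the Feigin-Frenkel centre are studied in \cite{ATV} and \cite{DL}, and the link between the $p$-curvature of opers and the Hitchin map is central to \cite{BT}. We therefore claim no novelty for that identity, although we prove the form we need. The use of supports modulo $p$ to study modules in characteristic zero follows \cite{Kon}. Lemma \ref{l:normal} adapts the reduction algorithm of \cite{BV}; compare the descent arguments of \cite{DeB}.

\section{The residue in positive characteristic}\label{s:residue}

\ssec{Recollections on Segal-Sugawara vectors}

\sssec{}
Let $\bV\simeq U(\fg_-)$ be the vacuum module, with vacuum vector $\mathbf v$ and translation operator $T$. Put $\fh_-=t^{-1}\fh[t^{-1}]$. Let $\pi:U(\fg_-)\to U(\fh_-)$ be the projection along
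\[
t^{-1}\fn[t^{-1}]\,U(\fg_-)+U(\fg_-)\,t^{-1}\fn^-[t^{-1}].
\]
It commutes with $T$ and is multiplicative on the elements of degree zero for the root lattice grading. We identify $U(\fh_-)$ with the differential polynomials in an $\fh^*$-valued function $b$, by $h_{-k-1}=\langle\partial^kb,h\rangle/k!$. The restriction of $\pi$ to $\fz$ gives the action of the centre on Wakimoto modules.

Let $\MT_i(b)$ be the coefficient $v_i$ in the form \eqref{eq:oper} of $\partial+\check f-b$. It equals $P_i(b)$ plus terms involving derivatives. We use the theorem of Feigin and Frenkel in the following form \cite[Chapter 8]{Fr}. There are vectors $S_i\in\fz$ of conformal weight $d_i$ such that
\[
\pi(S_i)=\MT_i(b),
\]
the $T^kS_i$ freely generate $\fz$, and $v_i(t)$ acts on every module by the field $Y(S_i,t)$. The symbol of $S_i$ is $P_i$ in the variables $x_{-1}$. Since $\pi$ is injective on $\fz$, the $S_i$ have rational coefficients in a Chevalley basis.

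\sssec{}\label{sss:D}
Let $D_n=U(\fg_-)^{\mathrm{op}}\otimes U(\fg_n)$. The algebra $\fg_-$ acts on $\bU_n$ on the left, and $\fg_n$ acts on the right by $\hfg$-endomorphisms. This makes $\bU_n$ a free right $D_n$-module on its generator. Central elements commute with both actions. Hence they act by left multiplication, through a homomorphism $\cZ_n\to D_n$.

Let $\ev(w)\in D_n\pp t$ be the result of applying $Y(w,t)$ to the generator. By the definition of the normally ordered product, $\ev$ is the anti-homomorphism with
\begin{equation}\label{eq:ev}
\ev(x_{-k-1})=\partial_t^{(k)}x(t),\qquad x(t)=\sum_{j<n}x_jt^{-j-1}.
\end{equation}
Here $\partial_t^{(k)}$ is the divided power. The map $\ev$ intertwines $T$ with $\partial_t$, and the image of $v_i(t)$ in $D_n\pp t$ is $\ev(S_i)$.

\sssec{}
All of the above, including the gauge transformation defining $\MT$, is defined over $\bZ[1/N!]$ for some $N$ depending only on $\fg$. We take $N$ sufficiently large. From now on, $\kk$ denotes an algebraically closed field of characteristic $p>N$, and we keep the same notation after base change to $\kk$.

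\ssec{The compatibility}

\sssec{The $p$-centre}
For $x$ in the Chevalley basis, put
\[
\xi(x_j)=x_j^p-(x^{[p]})_{pj}.
\]
This element is central in $U(\hfg)/(\mathbf 1-1)$. Indeed, the cocycle does not contribute to $(\ad\,x_j)^p$ because $\kappa(x,[x,\cdot\,])=0$, nor to $\ad\,(x^{[p]})_{pj}$ because $pj=0$. Extend $\xi$ to a ring homomorphism on $\Sym(\fg[t,t^{-1}])$, with $\xi(c)=c^p$ for $c\in\kk$. By Jacobson's formula, $\xi(y)=y^p-y^{[p]}$ for every $y$ in $\fg[t]$ or in $\fg_-$. Let $Q_i\in U(\fg_-)=\bV$ be the image under $\xi$ of $P_i$, written in the variables $x_{-1}$.

\sssec{The $p$-curvature}
Over a differential $\bF_p$-algebra with $\partial^p=0$, the $p$-th power of \eqref{eq:oper} is a horizontal $\cfg$-valued function. Define differential polynomials over $\bF_p$ by
\[
\Psi_i(v)=P_i(-\nabla^p).
\]
Then $\partial\Psi_i(v)=0$. If $v_j$ has weight $d_j$ and $\partial$ has weight $1$, then $\Psi_i$ is homogeneous of weight $pd_i$.

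The $p$-curvature of $\partial+\check f-b$ lies in the opposite Borel subalgebra and has Cartan component $-(b^{[p]}+\partial^{p-1}b)$. By gauge invariance,
\begin{equation}\label{eq:miura}
\Psi_i(\MT(b))=P_i(b^{[p]}+\partial^{p-1}b).
\end{equation}
Taking $b$ constant, we see that
\begin{equation}\label{eq:top}
\Psi_i=v_i^p+\text{terms involving derivatives}.
\end{equation}
For an oper $\chi$ over $\kk$, we have $\Psi_i(v)\in\kk\pp{t^p}$. We define
\[
\Res_p(\chi)=\big(\Psi_1(v)^{1/p},\dots,\Psi_\ell(v)^{1/p}\big)\in\fc\pp t.
\]

\begin{prop}\label{p:identity}
We have $\Psi_i(S_1,\dots,S_\ell)=Q_i$ in $\bV$.
\end{prop}

\begin{proof}
Let $\alpha$ be a root and let $k\geq0$. The automorphism $g_c=\exp(c\,\ad\,e_\alpha t^k)$ of $\hfg$ is defined over $\bZ[1/N!][c]$ and preserves $\fg[t]$. It therefore acts on $\bV$, also over $\kk$. We show that both sides are fixed by all the $g_c$, that they have the same image under $\pi$, and that $\pi$ is injective on fixed vectors.

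The left hand side is fixed because it is the reduction of an element of $\fz$. If $k=0$, then $Q_i$ is fixed because $P_i$ is $G$-invariant and $\xi$ is $G$-equivariant on $\fg_-$.

Suppose $k\geq1$. Let $x$ be a Chevalley basis vector, and let $y\in x_{-1}+\fg[t]$ be the image of $g_c(x_{-1})$ in the loop algebra. By Jacobson's formula, $g_c\xi(x_{-1})-\xi(y)$ lies in $\hfg$. It is central, hence a scalar $\gamma$. Thus
\[
g_c(\xi(x_{-1}))\mathbf v=\xi(x_{-1})\mathbf v+\gamma\mathbf v.
\]
Consider the gradings by conformal weight and by the root lattice. The coefficient of $c^j$ in $g_c$ can contribute to $\gamma$ only if $jk=p$ and $j\alpha+p\,\mathrm{wt}(x)=0$. This forces $j=p$, $k=1$ and $x=e_{-\alpha}$. In that case the usual $\Sl_2$ formula gives
\[
\gamma=c^p\prod_{j=0}^{p-1}\big(\kappa(e_\alpha,e_{-\alpha})-j\big)=0,
\]
since $\kappa(e_\alpha,e_{-\alpha})\in\bF_p$. So the central elements $g_c\xi(x_{-1})$ and $\xi(x_{-1})$ act in the same way on $\bV$. It follows that $Q_i$ is fixed.

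If $h$ is a simple coroot, then $\xi(h_{-1})=h_{-1}^p-h_{-p}=\langle b^{[p]}+\partial^{p-1}b,h\rangle$, because $(p-1)!=-1$. The monomials of $P_i$ which involve root vectors do not contribute to $\pi(Q_i)$. Hence $\pi(Q_i)=P_i(b^{[p]}+\partial^{p-1}b)$. By \eqref{eq:miura}, this equals $\pi(\Psi_i(S))$.

Finally, let $w\neq0$ be a fixed vector. Its symbol is a nonzero function on a jet space $\fg^*[t]/t^m$, invariant under the jets $U_{\alpha,m}$ of all root subgroups. The action map
\[
\prod_\alpha U_{\alpha,m}\times\fh^*[t]/t^m\to\fg^*[t]/t^m
\]
has surjective differential at $(1,h)$ for $h$ regular and constant, so it is dominant. Therefore the symbol has nonzero restriction to $\fh^*[t]/t^m$. This restriction is the top degree part of $\pi(w)$.
\end{proof}

\sssec{}
Let $\cC_n=\Sym(\fg[t,t^{-1}]/t^n\fg[t])$ be the ring of functions on $t^{-n}\fg^*\bb t$. Then $\xi$ maps $\cC_n$ to the centre of $D_n$. Let $P_{i,j}\in\cC_n$ be the coefficient of $t^j$ in $P_i(\varphi)$. Let $\Psi_{i,j}\in\cZ_n$ be the coefficient of $t^{pj}$ in $\Psi_i(v)$.

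\begin{cor}\label{c:comp}
The image of $\Psi_{i,j}$ in $D_n$ is $\xi(P_{i,j})$.
\end{cor}

\begin{proof}
The coefficients of $x(t)$ commute in $D_n$. Modulo $p$, the binomial coefficient $\binom{-j-1}{p-1}$ is $1$ if $p\mid j$ and $0$ otherwise. So \eqref{eq:ev} gives $\ev(\xi(x_{-1}))=\sum_j\xi(x_j)t^{-p(j+1)}$. Now apply $\ev$ to Proposition \ref{p:identity}.
\end{proof}

\ssec{Characteristic polynomials}\label{ss:char}

\sssec{}
For $m\geq0$, let $\bH_{n,m}=\bigoplus_{j=-n}^m\fg^*t^j$ and $\cC=\kk[\bH_{n,m}]$. Let $D$ be the quotient of $D_n$ by the $x_j$ with $j<-m-1$. It is the enveloping algebra of a finite dimensional Lie algebra. It is therefore a domain, and it is free over $\cC$, via $\xi$, of rank a power of $p$.

By \eqref{eq:ev}, the map $\cZ_n\to D$ factors through
\[
\cZ=\kk[v_{i,j}],\qquad -nd_i\leq j\leq md_i.
\]
The image of $v_{i,j}$ has symbol $P_{i,j}\in\cC$. Let $\cH\subset\cC$ be the subalgebra generated by these $P_{i,j}$.

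\begin{lem}\label{l:indep}
The differentials of the $P_{i,j}$, $-nd_i\leq j\leq md_i$, are generically linearly independent.
\end{lem}

\begin{proof}
Put $k=n+m$ and identify $\bH_{n,m}$ with $H^0(\mathbb P^1,\fg\otimes\cO(k))$. Let $(e,h,f)$ be a principal $\Sl_2$-triple. The section $\phi=f+t^ke$ is regular at every point of $\mathbb P^1$. By Kostant's differential criterion, the sequence
\[
\fg\otimes\cO\xrightarrow{\ \ad\,\phi\ }\fg\otimes\cO(k)\xrightarrow{\ dP\ }\bigoplus_i\cO(kd_i)\to0
\]
is exact. The kernel of $dP$ is a quotient of a trivial bundle, so it has no $H^1$. Hence $dP$ is surjective on global sections.
\end{proof}

\sssec{}
Thus $\cH$ is a polynomial ring. Define $\Psi:\cH\to\cZ$ by $P_{i,j}\mapsto\Psi_{i,j}$ and $c\mapsto c^p$ for $c\in\kk$. Then
\begin{equation}\label{eq:PsiRes}
\Psi(f)(\chi)=f(\Res_p\chi)^p.
\end{equation}
Filter $\cZ$ by $\deg v_{i,j}=d_i$. By \eqref{eq:top}, the leading term of $\Psi_{i,j}$ is $v_{i,j}^p$. So $\cZ$ is a free $\cH$-module, with basis the monomials in the $v_{i,j}$ whose exponents are less than $p$. For $z\in\cZ$, let $\Delta_z\in\cH[X]$ be the characteristic polynomial of multiplication by $z$.

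\begin{prop}\label{p:char}
The characteristic polynomial of left multiplication by $z$ on the free $\cC$-module $D$ is a positive power of $\Delta_z$.
\end{prop}

\begin{proof}
Corollary \ref{c:comp} gives a ring homomorphism $E=\cC\otimes_\cH\cZ\to D$. By Lemma \ref{l:indep}, the monomials in the $P_{i,j}$ with exponents less than $p$ are linearly independent over the subring $\cC^p$ of $p$-th powers. Taking symbols, we find that $E\to D$ is injective. So $E$ is a domain, and $E\otimes_\cC\mathrm{Frac}\,\cC$ is a field. Since $D\otimes_\cC\mathrm{Frac}\,\cC$ is a nonzero vector space over this field, the result follows.
\end{proof}

\section{Irregular types}\label{s:types}

\ssec{Reduction modulo $p$}

\begin{lem}\label{l:cont}
Work over $\kk$. Let $y\in\fh^*\otimes t^{-n}\bO$ and $y'\in\fh^*\otimes\overline F$. If $P(y)\equiv P(y')$ modulo $t^{n|W|}\bO$, then $y'\in Wy+\fh^*\otimes\bO$.
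\end{lem}

\begin{proof}
Put $Y=t^ny$ and $Y'=t^ny'$. Then $P(Y)\equiv P(Y')$ modulo $t^{n|W|}$, so $Y'$ is integral. Let $X$ be a variable in $\fh$. The product $\prod_w\langle Y'-wu,X\rangle$ is $W$-invariant in $u$, so it is a polynomial in $P(u)$ and $X$ with coefficients in $\bO$. It vanishes at $u=Y'$. Hence its value at $u=Y$ is divisible by $t^{n|W|}$. By Gauss's lemma, some $Y'-wY$ is divisible by $t^n$.
\end{proof}

\begin{lem}\label{l:spec}
Let $\chi$ be an oper and let $\varphi\in t^{-n}\fg^*\bb t$, both over $\bC$. Let $\lambda,\lambda'\in t^{-1}s^{-1}\fh^*[s^{-1}]$ represent their irregular types. There are an integer $K$ and a finitely generated subring $R\subset\bC$ with the following properties. The ring $R$ contains the coefficients of $\lambda$ and $\lambda'$, and those of $\chi$ and $\varphi$ in degrees less than $K$. For every homomorphism $R\to\kk$:
\begin{enumerate}
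\item[(i)] if $\chi'$ is an oper over $\kk$ congruent to $\chi$ modulo $t^K$, then $\irr(\Res_p\chi')$ is represented by the image of $\lambda$;
\item[(ii)] if $\varphi'\in\fg^*\pp t$ is defined over $\kk$ and congruent to $\varphi$ modulo $t^K$, then $\irr(\varphi')$ is represented by the image of $\lambda'$.
\end{enumerate}
\end{lem}

\begin{proof}
For (ii), truncate an eigenvalue of $\varphi$ to a finite sum $y$ with polar part $\lambda'$ and with $P(y)\equiv P(\varphi)$ modulo $t^{n|W|}$. For large $K$ and $R$ this congruence is inherited by $\varphi'$, and Lemma \ref{l:cont} applies.

For (i), recall that $\hG(\bC[s,s^{-1}])$ is dense in $\hG\pp s$. So some $g\in\hG(\bC[s,s^{-1}])$ takes $\chi$ to $\partial_t-\lambda+t^{-1}A$ with $A\in\cfg\bb s$. Choose $K$ so that $\Ad(g)(t^K\cfg\bb t)\subseteq\cfg\bb s$. Put $\Lambda=t\lambda$. Let $R$ contain the coefficients of $g^{\pm1}$ and the inverses of the leading coefficients of the nonzero $\alpha(\Lambda)$, for $\alpha$ a root of $\cfg$. Let $R$ also contain $1/M!$, where $M$ exceeds $r$ and the degree of $\Lambda$ in $s^{-1}$. With $\theta=t\partial_t$, the oper $\chi'$ is then gauge equivalent to a connection with
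\[
\nabla_\theta=\theta-\Lambda+A,\qquad A\in\cfg\bb s.
\]

Let $\check\fl$ be the centralizer of $\Lambda$. Suppose that the components $A_\alpha$, for $\alpha$ not a root of $\check\fl$, are divisible by $s^k$. For such an $\alpha$, the series $c=A_\alpha/\alpha(\Lambda)$ is divisible by $s^{k+1}$. The gauge transformation $\exp(-c\check e_\alpha)$ removes $A_\alpha$ modulo $s^{k+1}$, and leaves the other components of $A$ unchanged modulo $s^{k+1}$. Iterating, we may assume that $A\in\check\fl\bb s$.

Now $\Lambda$ is central in $\check\fl\pp s$, and $\theta^{p-1}\Lambda=\Lambda$ by the choice of $M$. Therefore
\[
t^p\nabla^p=\nabla_\theta^p-\nabla_\theta=-\Lambda^{[p]}+\big((\theta+A)^p-(\theta+A)\big).
\]
The last term lies in $\check\fl\bb s$. So $P(-\nabla^p)$ has an eigenvalue in $\lambda^{[p]}+\fh^*\otimes t^{-p}\bO$. Taking $p$-th roots gives (i).
\end{proof}

\ssec{Moving the regular part of the spectrum}

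We identify $\fg^*$ with $\fg$ by the Killing form. Let $\fI=\fh+\fI^+$ be the Iwahori subalgebra, so that $(\fI^+)^\perp=t^{-1}\fI$.

\begin{prop}\label{p:move}
Suppose that $\kk$ is uncountable. Let $\varphi\in t^{-n}\fg\bb t$ and $a\in\fc[t,t^{-1}]$ have the same irregular type. Then, for all large $m$, the point $a$ lies in the Zariski closure of $P\big((\varphi+t^{-1}\fI)\cap\bH_{n,m}\big)$.
\end{prop}

For the proof, we replace $\varphi$ by $t\varphi$ and $a_i$ by $t^{d_i}a_i$. The coset becomes $\varphi+\fI$, and irregular types become eigenvalues modulo $\bO$.

\sssec{}
Let $s^r=t$ with $p\nmid r$, and let $\zeta$ be a primitive $r$-th root of unity. For $\sigma\in G$ with $\sigma^r=1$, a superscript $\sigma$ on a space of series denotes those satisfying $x(\zeta s)=\sigma x(s)$. These spaces do not change if we replace $s$ and $\zeta$ by further roots of order prime to $p$.

We use Hensel's lemma in equivariant form. Let $X\to Y$ be a $\bZ/r$-equivariant morphism, smooth at a fixed point $x$. Given an equivariant arc in $Y$, any equivariant lift of it modulo $s^k$, $k\geq1$, passing through $x$ extends to an equivariant lift. Indeed, the lifts to the next order form an affine space, and we can average.

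We also use the following standard facts, valid as $p$ is large; see \cite{Jan} and \cite{Slo}. Let $e$ be a nilpotent element of the Lie algebra $\fl$ of a reductive group $L$ of rank at most $\ell$.
\begin{itemize}
\item The $\Sl_2$-triples $(e,h,f)$ form a torsor under a connected unipotent group.
\item The slice $\cS=e+\fl^f$ meets every regular semisimple orbit, and $L\times\cS\to\fl$ is smooth.
\item The orbit of a nilpotent element of $\cS\setminus\{e\}$ has larger dimension than that of $e$.
\end{itemize}

\begin{lem}\label{l:normal}
There exist $r$ and $\sigma$ as above, a $\sigma$-stable Levi subalgebra $\fl$, a possibly zero $\Sl_2$-triple $(e,h,f)$ in $\fl^\sigma$, and an element $\lambda\in(s^{-1}\fl[s^{-1}])^\sigma$ with centralizer $\fl$, such that
\[
P(\varphi)\in P\big(\lambda+e+\fl^f\bb s^\sigma\big)\subseteq P(\varphi+\fI).
\]
\end{lem}

\begin{proof}
Call $(r,\sigma,\fl,\phi)$ a \emph{stage} if $\fl$ is a $\sigma$-stable Levi subalgebra, $\phi\in\fl\pp s^\sigma$, no eigenvalue of $\ad\,\phi$ on $\fg/\fl$ is integral, and
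\[
P(\phi)=P(\varphi),\qquad P(\phi+\fl\bb s^\sigma)\subseteq P(\varphi+\fI).
\]
Let $r$ be the Coxeter number and $\sigma=\check\rho(\zeta)$. Then $\Ad\,\check\rho(s)$ takes $\fI$ to $\fg\bb s^\sigma$. This gives a first stage, with $\fl=\fg$.

Given a stage, write $\phi=\lambda+s^{-q}\Phi$, where $\lambda$ is central in $\fl\pp s$, $\Phi\in[\fl,\fl]\bb s$, and $q\geq0$ is minimal. If $q=0$, we stop and take $e=f=0$. Otherwise $x=\Phi(0)$ is nonzero and fixed by $\zeta^q\sigma$.

Suppose that $x$ is not nilpotent. Let $\fl'\subsetneq\fl$ be the centralizer of its semisimple part. The map $L\times\fl'\to\fl$ is smooth at $(1,x)$. By Hensel's lemma, an element of $L\bb s^\sigma$ congruent to $1$ modulo $s$ conjugates $\phi$ into $\fl'\pp s$. The eigenvalues on $\fl/\fl'$ have poles of order $q$. So we obtain a stage with the smaller Levi subalgebra $\fl'$.

Suppose that $x=e$ is nilpotent. As $p\nmid r$, we can choose a triple with $\sigma h=h$ and $\sigma f=\zeta^qf$. The cocharacter $\gamma$ corresponding to $h$ commutes with $\sigma$. By Hensel's lemma for $L\times\cS\to\fl$, we may assume that $\Phi=e+\sum_{j\geq0}y_j$, where $y_j\in s\fl^f\bb s$ has $\gamma$-weight $-j$. Put
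\[
\epsilon=\min\Big(\frac q2,\ \min_j\frac{\mathrm{ord}_s\,y_j}{j+2}\Big)>0.
\]
Its denominator is at most twice the Coxeter number. After passing to a root of $s$ of order prime to $p$, we may assume that $\epsilon$ is an integer. Let $\sigma'=\gamma(\zeta^\epsilon)\sigma$, $q'=q-2\epsilon$, and
\[
\phi'=\Ad\,\gamma(s^\epsilon)\phi=\lambda+s^{-q'}\Phi',\qquad \Phi'=e+\sum_js^{-(j+2)\epsilon}y_j\in\cS\bb s.
\]
Then $\phi'\in\fl\pp s^{\sigma'}$. The weights of $\gamma$ on $\fl^f$ are nonpositive, so $\Ad\,\gamma(s^{-\epsilon})$ maps $\fl^f\bb s^{\sigma'}$ into $\fl\bb s^\sigma$. Hence
\begin{equation}\label{eq:shear}
P(\phi'+\fl^f\bb s^{\sigma'})\subseteq P(\varphi+\fI).
\end{equation}

If $q'=0$, then $\sigma'$ fixes the triple and we stop. If $q'>0$, apply Hensel's lemma to the lift $(1,\Phi')$ modulo $s^{q'}$. It shows that every element of $\phi'+\fl\bb s^{\sigma'}$ is conjugate to an element of $\phi'+\fl^f\bb s^{\sigma'}$. By \eqref{eq:shear}, we have a new stage. Its leading coefficient lies in $\cS\setminus\{e\}$, so it is either not nilpotent or nilpotent with a larger orbit.

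The process therefore stops. Since the centre of $\fl$ lies in $\fl^f$, we may then discard the integral part of $\lambda$. The condition on the eigenvalues on $\fg/\fl$ shows that the centralizer of $\lambda$ is exactly $\fl$.
\end{proof}

\sssec{Proof of Proposition \ref{p:move}}
Take the data of Lemma \ref{l:normal}. By \cite[Theorem 7.5]{St}, $\sigma$ preserves a Borel subalgebra of $\fl$ and a Cartan subalgebra $\ft$ in it. Thus $\ft^\sigma$ contains an element regular in $\fl$, namely the sum of the positive coroots. Let $\fc_L=\ft/W_L$, with coordinates in which $\sigma$ acts linearly. Define
\[
\beta:\fc_L\bb s^\sigma\to\fc\pp t,\qquad \beta(c)=P(\lambda+c).
\]

First, every $a'\in\fc\pp t$ with the irregular type of $\varphi$ lies in the image of $\beta$. Indeed, $a'$ has an eigenvalue $\lambda+y$ with $y\in\ft\otimes\bO$. Let $c$ be the image of $y$ in $\fc_L$. The stabilizer of $\lambda$ in $W$ is $W_L$, so $c$ is the only integral point of $\fc_L$ with $P(\lambda+c)=a'$. It is separable over $\kk\pp s$, because $\fc_L\to\fc$ is \'etale at $\lambda+c$. By uniqueness, it is defined over $\kk\pp s$ and equivariant.

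Call such an $a'$ \emph{generic} if $c(0)$ is regular, that is, if $\alpha(y)$ is a unit for every root $\alpha$ of $\fl$. We claim that a generic $a'$ lies in $P(\varphi+\fI)$. The map $\ft^\sigma\to\fc_L^\sigma$ is finite, and it is \'etale at regular points, so it is surjective. The slice $\cS^\sigma$ meets every regular semisimple orbit of $\fl^\sigma$. Hence some $x\in\cS^\sigma$ maps to $c(0)$. As $x$ is regular in $\fl$, the map $\cS\to\fc_L$ is smooth at $x$. Hensel's lemma lifts $c$ to $\cS\bb s^\sigma$, and the claim follows from Lemma \ref{l:normal}.

Next, let $a'$ be a generic Laurent polynomial, and write $a'=P(\phi)$ with $\phi\in\varphi+\fI$. Then $\phi$ is regular semisimple. Torsors under tori over $\kk\pp t$ are trivial \cite[X, \S7]{Se}. So $\phi=\Ad(g)\phi_0$, where $g\in G\pp t$ and $\phi_0\in\fg[t,t^{-1}]$ is the point of the Kostant slice above $a'$. Since $G(\kk[t,t^{-1}])$ is dense in $G\pp t$ and $\varphi+\fI$ is open, we can choose $\phi$ to be a Laurent polynomial.

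Finally, write $a=\beta(c)$, and choose $c'\in\fc_L^\sigma$ with $c(0)+c'$ regular. For $\tau\in\kk$, let $a_\tau$ be the truncation of $\beta(c+\tau c')$ at a fixed high order. It depends polynomially on $\tau$, and $a_0=a$. By Lemma \ref{l:cont} and our rescaling, truncation changes the eigenvalue only modulo $t\bO$. So for all but finitely many $\tau$, the point $a_\tau$ is generic, and hence is the image of a Laurent polynomial in $\varphi+\fI$. As $\kk$ is uncountable, one bound on the degree serves for infinitely many $\tau$. The closure in the proposition therefore contains every $a_\tau$, and in particular $a$. \qed

\section{Proofs of the main theorems}\label{s:proofs}

\ssec{Proof of Theorem \ref{t:main}}

\sssec{}\label{sss:domain}
Write $\bM=\bM(\psi)$, with generator $\mathbf m$, and let $\bar\fk$ be the image of $\fk$ in $\fg_n$. Choose a finitely generated subring $R\subset\bC$ over which $\psi$ is defined and $\bar\fk$ has a basis extending to a basis of $\fg_n$. Then $\bM$ has a free $R$-form, compatible with base change. We will enlarge $R$ as needed.

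Inverting finitely many primes, we ensure that after any base change to $\kk$ we have $y^{[p]}=0$ for all $y\in\bar\fk$. This is possible because $\fk\subseteq\fI^+$. Thus
\begin{equation}\label{eq:pchar}
\xi(y)\mathbf m=\psi(y)^p\mathbf m,\qquad y\in\bar\fk.
\end{equation}

Over any field, the endomorphism ring of $\bM$ has no zero divisors. Indeed, $\gr\,\bM$ is a polynomial ring, and a nonzero endomorphism $f$ multiplies symbols by the symbol of $f(\mathbf m)$. In particular, the annihilator of $\bM$ in $\cZ_n$ is prime.

\sssec{Functions vanishing on $\Sigma(\psi)$ annihilate $\bM$}
Let $z\in\cZ_n$ with $z\mathbf m\neq0$. We must find $\chi\in\Sigma(\psi)\cap\Op_n$ with $z(\chi)\neq0$. We may assume that $z$ is defined over $R$ and that some coordinate of $z\mathbf m$ is a unit in $R$.

Let $\mathfrak p$ be a maximal ideal of $R$, with residue characteristic $p$. The images of $\cZ_n$ and $\xi(\cC_n)$ generate a commutative ring of endomorphisms of the reduction of $\bM$ modulo $\mathfrak p$. By \S\ref{sss:domain}, it is a countable domain. Let $\kk_{\mathfrak p}$ be an algebraic closure of its fraction field.

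The map $\cZ_n\to\kk_{\mathfrak p}$ is an oper $\chi_{\mathfrak p}$ with $z(\chi_{\mathfrak p})\neq0$. The map $f\mapsto\xi(f)^{1/p}$ from $\cC_n$ to $\kk_{\mathfrak p}$ is a point $\varphi_{\mathfrak p}$ of $t^{-n}\fg^*\bb t$. By \eqref{eq:pchar} and Corollary \ref{c:comp},
\begin{equation}\label{eq:match}
\varphi_{\mathfrak p}\in\psi+\fk^\perp,\qquad \Res_p(\chi_{\mathfrak p})=P(\varphi_{\mathfrak p}).
\end{equation}

Choose an ultrafilter on the countable set of maximal ideals of $R$ which contains every nonempty open subset. The ultraproduct of the $\kk_{\mathfrak p}$ is an algebraically closed field containing $R$, and it has the cardinality of the continuum. We may therefore identify it with $\bC$ as an $R$-algebra. Taking ultraproducts coefficient by coefficient, we obtain $\chi\in\Op_n$ and $\varphi\in\psi+\fk^\perp$ over $\bC$, with $z(\chi)\neq0$.

Apply Lemma \ref{l:spec} to $\chi$ and $\varphi$, and call the resulting ring $R'$. Choose representatives of finitely many generators of $R'$. They define homomorphisms $R'\to\kk_{\mathfrak p}$ for almost all $\mathfrak p$. Again for almost all $\mathfrak p$, the images of $\chi$ and $\varphi$ modulo $t^K$ agree with $\chi_{\mathfrak p}$ and $\varphi_{\mathfrak p}$.

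By the lemma and \eqref{eq:match}, the images of $\lambda$ and $\lambda'$ are $W$-conjugate for almost all $\mathfrak p$. Since $W$ is finite, $\lambda$ and $\lambda'$ are $W$-conjugate. Thus $\chi\in\Sigma(\psi)$.

\sssec{The annihilator of $\bM$ vanishes on $\Sigma(\psi)$}
Let $\varphi\in\psi+\fk^\perp$, and let $\chi$ be an oper with $\irr(\chi)=\irr(\varphi)$. Increase $n$, if necessary, so that $\chi\in\Op_n$. Suppose that $z\in\cZ_n$ annihilates $\bM$ and that $z(\chi)\neq0$.

Take $K$ and $R$ as in Lemma \ref{l:spec}. Enlarge them so that $z$ is defined over $R$ and involves only the $v_{i,j}$ with $j<K$, and so that $z(\chi)$ is a unit in $R$. Choose a homomorphism $R\to\kk$ with $\kk$ uncountable. Let $\chi'$ and $\varphi'$ be the images of the truncations of $\chi$ and $\varphi$ below $t^K$. Then $z(\chi')\neq0$, and the Laurent polynomial $a=\Res_p(\chi')$ has the irregular type of $\varphi'$.

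Since $t^{-1}\fI\subseteq\fk^\perp$, Proposition \ref{p:move} shows that for large $m$ the point $a$ lies in the closure of $P(\Omega)$, where
\[
\Omega=(\psi+\fk^\perp)\cap\bH_{n,m}.
\]
We use the notation of \S\ref{ss:char}, with $m$ so large that $\chi'$ is a point of $\Spec\cZ$.

Let $\mathfrak u$ be the quotient of $U(\bar\fk)$ by the elements $y^p-\psi(y)^p$. It is finite dimensional, and by Engel's theorem its only simple module is $\psi$. So the $\hfg$-module $\bU_n\otimes_{U(\bar\fk)}\mathfrak u$ has a finite filtration with subquotients $\bM$, and $z$ acts nilpotently on it. By \S\ref{sss:D}, this module is the quotient of $D_n$ by the central elements $\xi(y)-\psi(y)^p$, $y\in\bar\fk$. Hence $z$ acts nilpotently on the fibre of the $\cC$-module $D$ at every point of $\Omega$.

By Proposition \ref{p:char}, the non-leading coefficients of $\Delta_z$ vanish on $P(\Omega)$, and therefore at $a$. Evaluate the Cayley-Hamilton identity for $z$ at $\chi'$. By \eqref{eq:PsiRes}, we obtain $z(\chi')=0$, a contradiction.

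Thus $\Sigma(\psi)$ lies in the support of $\bM$. In particular, it lies in $\Op_n$ for the original value of $n$. \qed

\ssec{Proof of Theorem \ref{t:shift}}

\sssec{}
Take $n=1$ and $m=0$ in \S\ref{ss:char}; the rings $D$, $\cC$, $\cZ$ and $\cH$ make sense over $\bC$ as well. Then
\[
D=\Sym(\fg t^{-1})\otimes U(\fg),\qquad \cC=\Sym(\fg t^{-1})\otimes\Sym(\fg).
\]
Specialize $x_{-1}$ to $\mu(x)$. The image of $\cH$ in $\Sym(\fg)$ is $\bA_\mu$. Comparing \eqref{eq:ev} with \eqref{eq:shift} for $u=-t$, we see that the image of $\cZ$ in $U(\fg)$ is the image of $\cA_\mu$ under the antipode. Its associated graded is therefore $\gr\,\cA_\mu$.

Let $z\in\cZ$ have nonzero image $z_\mu\in U(\fg)$, with symbol $f$. Choose a finitely generated subring $R\subset\bC$ over which $\mu$ and $z$ are defined and in which $N!$ and some coefficient of $f$ are units.

\sssec{}
Consider a base change $R\to\kk$, and put $d=\dim\fg$. Regard $U(\fg)$ as a free $\Sym(\fg)$-module via $\xi$. Let $\delta\in\Sym(\fg)$ be the determinant of left multiplication by $z_\mu$. The norm of $f$ from $\Sym(\fg)$ to its subring of $p$-th powers is $f^{p^d}$. Hence the top degree component of $\delta$ is $f^{p^{d-1}}$.

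The specialization of the $\cC$-module $D$ at $\mu$ is $B\otimes U(\fg)$, where $B$ is the quotient of $\Sym(\fg t^{-1})$ by the elements $(x_{-1}-\mu(x))^p$. The ring $B$ is local of dimension $p^d$, so the determinant of $z$ on this module is $\delta^{p^d}$. By Proposition \ref{p:char}, this determinant lies in $\bA_\mu$. As $\bA_\mu$ is a graded subalgebra, we conclude that
\begin{equation}\label{eq:power}
f^{p^{2d-1}}\in\bA_\mu\quad\text{over }\kk.
\end{equation}

\sssec{}
Let $A\subset\Sym(\fg_R)$ be the $R$-algebra generated by the $\partial_\mu^kP_i$, and let $A'=A[f]$. For a morphism of schemes of finite type over $R$, the properties of being dominant, finite or radicial on fibres are constructible on $\Spec R$. So is the geometric integrality of fibres \cite[9.6.1, 9.7.7]{EGA}.

After localizing $R$, we may therefore assume that $A\otimes\kk$ and $A'\otimes\kk$ embed in $\Sym(\fg_\kk)$ for every $R\to\kk$. By \eqref{eq:power}, the morphism $\Spec A'\to\Spec A$ is then finite and radicial over every closed point of $\Spec R$. The closed points are dense, so the same holds over the generic point, and hence over $\bC$.

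In characteristic zero, a finite radicial extension of domains is birational. So $f$ lies in the normalization of $\bA_\mu$. This holds for every symbol $f$, and the normalization is a finite $\bA_\mu$-module. Thus $\gr\,\cA_\mu$ is finite and birational over $\bA_\mu$. It is generated by finitely many symbols, each of which generates a radicial extension, so the map on spectra is bijective. Such an extension is trivial when $\bA_\mu$ is seminormal. \qed

\end{document}
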